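# Equilibrium densities of totally asymmetric attractive systems in an ergodic environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider totally asymmetric attractive particle systems on $\mathbb Z$ with bounded occupation numbers, in a stationary ergodic environment. Their equilibria are not explicit, and were known to exist only for an unspecified closed set of densities. We prove that an equilibrium exists at every density where the flux is not locally constant, and that its current is dominated in convex order by a Poisson variable. No convexity of the flux and no mixing of the environment are assumed. For disordered $K$-exclusion the excluded densities are exactly the missing ones.

## 1. Introduction

The derivation of a hydrodynamic limit usually starts from a family of equilibria indexed by the density. For attractive systems on $\mathbb Z$ one can do without an explicit family. This was shown for $K$-exclusion by Seppäläinen [14] and Rezakhanlou [13], and for general misanthrope processes by Bahadoran, Guiol, Ravishankar and Saada, in probability [2], almost surely [3] and in a random environment [4].

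In these works the equilibria are indexed by a closed set $\mathcal R\subset[0,K]$, and the flux is interpolated linearly across the gaps of $\mathcal R$. A gap means phase separation: at a density inside it, every translation invariant stationary state is a mixture of states of other densities. The hydrodynamic equation does not show whether this happens, and little is known about $\mathcal R$. For homogeneous totally asymmetric $K$-exclusion, $0$ and $K$ are accumulation points of it [2].

In a random environment gaps are expected. Tripathy and Barma [16] predicted that the disordered totally asymmetric exclusion process separates into two phases pinned by bottlenecks, on an interval of densities where the flux is constant; see also Krug [9]. The existence of this plateau was proved by Bahadoran and Bodineau [1] for dilute disorder and by Sly [15] for i.i.d. disorder. In this picture, plateaus should be the only place where phases separate.

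A similar problem arises for fixed points of the $\cdot/GI/1$ queue [11], where it is tied to corners of a last-passage shape function. Corners have recently been excluded in planar first-passage [12] and last-passage [8] percolation. Those proofs use independent weights and an optimization over paths. Our environment is frozen in time, and our flux need not be concave, so they do not apply.

We prove that, for totally asymmetric misanthrope and $k$-step processes in any ergodic environment, **every gap of $\mathcal R$ lies in a plateau of the flux**.

The proof rests on an inequality for finite stationary systems. Seen from a given bond, the height profile just after a jump is stochastically lower than at a typical time. We obtain it by deleting one clock ring and moving the deleted ring from the present to the remote past. Each transposition of two successive rings contributes a term of the same sign. It follows that stationary currents fluctuate no more than a Poisson process, a one-sided counterpart of Burke's theorem [5]. Phases carrying different currents therefore cannot alternate in time. A maximum principle transfers this to infinite volume.

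We do not settle the whole problem left by [2, 3]. Our particles move in one direction and never jump over a vacancy. Two-sided kernels, and long jumps of the type $p(y-x)b(\eta(x),\eta(y))$, are not covered. We describe the densities inside a plateau only for $K$-exclusion.

Section 2 defines the model and states the results. Section 3 treats the finite system, Section 4 proves the main theorem, and Section 5 deals with $K$-exclusion.

## 2. Notation and results

Fix integers $K,M\ge1$ and a constant $c>0$. Configurations belong to $\mathbf X=\{0,\dots,K\}^{\mathbb Z}$, and $\tau_x$ is the spatial shift. We write $P_a$ for a Poisson variable with mean $a$. The relation $Y\le_{cx}Z$ means $\mathbb E\phi(Y)\le\mathbb E\phi(Z)$ for all convex $\phi$.

### 2.1 The system and its graphical construction

A particle leaving $x$ goes to the first site on its right that is not full. Set
$$y_x=\inf\{y>x:\eta(y)<K\},\qquad v_x=K(y_x-x-1)+\eta(y_x),$$
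with $v_x=\infty$ if $y_x=\infty$. An environment is a sequence $\alpha=(b_x)_{x\in\mathbb Z}$ of $[0,1]$-valued functions $b_x(n,v)$ such that:

- **(A1)** $b_x(0,v)=0$, and $b_x(n,v)=0$ for $v\ge KM$;
- **(A2)** $b_x$ is nondecreasing in $n$ and nonincreasing in $v$;
- **(A3)** $b_x(1,K-1)\ge c+b_x(K,K)$.

Environments form a compact space $\mathbf A$, on which we fix a shift-ergodic probability measure $Q$. The generator is
$$L_\alpha f(\eta)=\sum_{x\in\mathbb Z}b_x(\eta(x),v_x)\,[f(\eta^{x,y_x})-f(\eta)].$$

For $M=1$ this is the general totally asymmetric nearest-neighbor misanthrope process [6], with site-dependent rates. It includes $K$-exclusion,
$$b_x(n,v)=\alpha(x)\mathbf 1_{\{n>0,\ v<K\}},\qquad \alpha(x)\in[c,1].\tag{1}$$
For $M>1$ it includes the totally asymmetric $k$-step $K$-exclusion processes of [4] in which unit jumps are faster than longer ones by at least $c$.

The process is driven by a Poisson point process of unit intensity on $\mathbb R^+\times\mathbb Z\times[0,1]$. At a point $(t,x,u)$, the *mark* $p=(x,u)$ moves a particle from $x$ to $y_x$ if $u<b_x(\eta(x),v_x)$. We denote this map by $U_p$. A mark with $0\le u-b_x(K,K)<c$ is called a *unit mark*. By (A3), it moves a particle from $x$ to $x+1$ when this is possible, and does nothing otherwise.

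A *height function* for $\eta$ is a map $h:\mathbb Z\to\mathbb Z$ with $h(x-1)-h(x)=\eta(x)$. A jump from $x$ to $y$ adds one to $h$ on $[x,y)$, and $U_p$ acts on heights accordingly. The current through the bond $(x,x+1)$ is
$$\mathcal J_t(x)=h_t(x)-h_0(x).$$
It is at most the number of marks at the sites $x-M+1,\dots,x$ up to time $t$.

### 2.2 Main results

Let $\mathcal E_Q$ be the set of probability measures on $\mathbf A\times\mathbf X$ that have first marginal $Q$ and are invariant under the shift and the dynamics. Its extreme points are called *equilibria*.

By Proposition 2.1 below, the equilibria form a family $(\nu^\rho)_{\rho\in\mathcal R}$ indexed by their density. Let $G(\rho)$ be the mean of $\mathcal J_1(0)$ under $\nu^\rho$, and interpolate $G$ linearly outside $\mathcal R$. This is the definition of the hydrodynamic flux in [3, 4]. Put
$$\mathcal P=\{\rho\in[0,K]: G\text{ is constant on a neighborhood of }\rho\text{ in }[0,K]\}.$$

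**Theorem 2.1.** *Assume (A1)–(A3) and let $\rho\in[0,K]\setminus\mathcal P$.*

*(i) We have $\rho\in\mathcal R$.*

*(ii) For $Q$-a.e. $\alpha$, the process started from $\nu^\rho(\cdot\,|\alpha)$ satisfies, for all $x\in\mathbb Z$ and $t\ge0$,*
$$\mathcal J_t(x)\le_{cx}P_{G(\rho)t}.\tag{2}$$

In particular, the quenched variance of the current is at most $G(\rho)t$. The next result shows that plateaus must be excluded.

**Theorem 2.2.** *For the rates (1), $G$ is concave. If $[\rho_-,\rho_+]$ is the set where it is maximal, then*
$$\mathcal R=[0,\rho_-]\cup[\rho_+,K],$$
*and $G$ is strictly concave on each of these two intervals.*

By [15], $\rho_-<\rho_+$ when $K=1$ and the $\alpha(x)$ are i.i.d. and nonconstant.

### 2.3 Monotonicity and invariant measures

**Lemma 2.1.** *Let $p,q$ be marks, with $p$ at site $x$.*

*(i) $h\le U_ph\le h+1$ and $U_p(h+1)=U_ph+1$.*

*(ii) If $h\le h'$ on $[x-1,x+M]$, then $U_ph\le U_ph'$ there.*

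*(iii) If $\eta\le\eta'$, then $U_p\eta\le U_p\eta'$.*

*(iv) If $U_ph\not\le U_qh$, then $U_pU_qh\le U_qU_ph$.*

*Proof.* Statement (i) is clear.

(ii) Suppose that $p$ raises $h$ on $[x,y)$ and that $h(z)=h'(z)$ for some $z\in[x,y)$. We show that $p$ raises $h'$ at $z$. The sites of $(x,z]$ are full for $h$, so
$$h'(x)\le h'(z)+K(z-x)=h(x).$$
Hence $h'=h$ on $[x,z]$ and $\eta'(x)\ge\eta(x)$. Also $h'(x)-h'(y)\le h(x)-h(y)=v_x$. Thus the target for $h'$ lies in $(z,y]$, and $v'_x\le v_x$. The claim follows from (A2).

(iii) The order can fail in two ways. If $\eta$ gains a particle at a site $y$ with $\eta(y)=\eta'(y)$, then $\eta'$ has the same target and $v_x'=v_x$, so $\eta'$ makes the same jump. If $\eta'$ loses a particle at $x$ and $\eta(x)=\eta'(x)$, then $v_x\le v'_x$, so $\eta$ loses one too.

(iv) By assumption $p$ acts on $h$. If $q$ does not, then $U_pU_qh=U_ph\le U_qU_ph$. Suppose that both act.

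If their targets coincide, the source $x'$ of $q$ lies strictly between $x$ and the target. After $q$ has acted, $x'$ is not full, so $p$ raises at most $[x,x')$. Hence $U_pU_qh\le U_ph\le U_qU_ph$.

If their targets differ, the raised intervals are disjoint, and neither jump changes the target of the other. By (ii), each mark still acts after the other. The two compositions are then equal. $\square$

By (ii), an inequality between heights can fail at a point only through a time-ordered chain of nearby marks coming from a place where it failed initially. Counting chains gives the usual *finite propagation property*. There are constants $V,C$ such that, for $R\ge Vt$ and outside an event of probability at most $Ce^{-R}$ depending only on the marks,
$$h_0\le h_0'\text{ on }[x-R,x+R]\ \Longrightarrow\ h_s(x)\le h_s'(x)\text{ for all }s\le t.\tag{3}$$

The next proposition is of the same kind as those in [2, 4, 13] and rests on Liggett's coupling argument [10]. We prove it for the present class in the Appendix.

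**Proposition 2.1.** *The equilibria form a weakly continuous family $(\nu^\rho)_{\rho\in\mathcal R}$, where $\mathcal R$ is closed and contains $0$ and $K$. Under $\nu^\rho$, almost surely, $\eta$ has density $\rho$ and $\mathcal J_t(0)/t\to G(\rho)$. The measures $\nu^\rho(\cdot\,|\alpha)$ are stochastically ordered, and $G$ is Lipschitz continuous.*

Let $h^\rho$ be the height process started from $\nu^\rho$, with $h_0^\rho(0)=0$. Apply the law of large numbers for the current at finitely many points, and use that heights are $K$-Lipschitz in space. This gives, for every $A>0$,
$$\sup_{|x|\le AN,\ t\le AN}\big|h_t^\rho(x)+\rho x-G(\rho)t\big|=o(N)\quad\text{in probability.}\tag{4}$$

## 3. Currents in a finite system

### 3.1 The finite system

Fix $\alpha$, a parameter $\beta\in[0,1]$, and integers $N>M$ and $0\le n_-<n_+<KN$. The system lives on the sites $1,\dots,N$ and has heights $h(0),\dots,h(N)$. Its number of particles $n(h)=h(0)-h(N)$ is kept in $[n_-,n_+]$ by the following rules.

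- A mark at $x\in[1,N]$ acts as before, with the convention $\eta(N+1)=0$. A jump to $N+1$ is suppressed if $n(h)=n_-$.
- A mark $(x,u)$ with $-M<x\le0$ adds a particle at the first non-full site $y\ge1$, provided that $y\le M$, $u<\beta$ and $n(h)<n_+$. We regard this as a jump from $0$ to $y$.

Statements (i), (ii) and (iv) of Lemma 2.1 remain true, with (ii) assuming $h\le h'$ on all of $[0,N]$. Only the constraints on $n(h)$ need checking in (ii). For an entrance, the proof gives $h'(0)=h(0)$, so $n(h')\le n(h)<n_+$. If the target for $h'$ is $N+1$, then so is the target for $h$, and $h'(N)=h(N)$. Hence $n(h')\ge n(h)>n_-$.

The same argument compares the finite system with the infinite one. Let $\bar h$ be a height function on $\mathbb Z$, and let $\beta=1$. Then, for every mark $p$,
$$\bar h\le h\text{ on }[0,N],\quad n_-<n(\bar h)<n_+\quad\Longrightarrow\quad U_p\bar h\le U_ph\text{ on }[0,N].\tag{5}$$
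Indeed, a mark at $x\le0$ that raises $\bar h$ inside $[0,N]$ has $x>-M$ and a target at most $M$. For a jump of $\bar h$ that leaves $[1,N]$, the convention $\eta(N+1)=0$ only lowers $v_x$.

Sweeping the sites $1,\dots,N$ with unit marks $KN^2$ times sends every configuration to the one with $n_-$ particles packed on the right. We call such a sequence of marks a *reset*. Since resets have positive probability, there is a unique stationary law $\pi$. It is continuous in $\beta$, and so is its mean current $J$, which is the same through all bonds. Moreover $J=0$ when $\beta=0$.

### 3.2 The basic inequality

Fix $x\in[0,N]$ and write $[h]=h-h(x)$. We identify a configuration with $[h]$ and order configurations by the pointwise order on $[h]$. Assume $J>0$. Let $\hat\pi$ be the stationary law of $[h]$ just after an increase of $h(x)$:
$$J\,\hat\pi(\psi)=\int\pi(dh)\sum_{z=1-M}^{N}\int_0^1\psi\big([U_{z,u}h]\big)\,\big(U_{z,u}h(x)-h(x)\big)\,du.$$

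**Lemma 3.1.** *For every nondecreasing $\psi$, we have $\hat\pi(\psi)\le\pi(\psi)$.*

*Proof.* Start from a configuration with law $\pi$, and apply $n$ independent marks, each uniform on $\{1-M,\dots,N\}\times[0,1]$. Each step preserves $\pi$ and increases $h(x)$ by $J/\Lambda$ on average, where $\Lambda=N+M$.

Let $H$ be the final height function, and $H^{(i)}$ the one obtained when the $i$-th mark is omitted. By Lemma 2.1 (i) and (ii), $H-1\le H^{(i)}\le H$. Define
$$a_i=\mathbb E\Big[\psi([H])\,\big(H(x)-H^{(i)}(x)\big)\Big].$$

*Step one: the two ends.* By the definition of $\hat\pi$, we have $a_n=J\hat\pi(\psi)/\Lambda$.

The variable $D=H(x)-H^{(1)}(x)$ takes values in $\{0,1\}$ and has mean
$$nJ/\Lambda-(n-1)J/\Lambda=J/\Lambda.$$
With probability tending to one, a reset occurs among the marks $2,\dots,\lfloor n/2\rfloor$, and another among the later marks. After the first reset the two height functions differ by a constant. So $D$ is then determined by the initial state and the first half of the marks. Because of the second reset, $[H]$ is determined by the second half. Since $[H]$ has law $\pi$, it follows that $a_1\to J\pi(\psi)/\Lambda$ as $n\to\infty$.

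*Step two: $a_i\ge a_{i+1}$.* Let $p,q$ be the marks with indices $i,i+1$. Let $h$ be the height just before them, and $F$ the composition of all later marks. The map $F$ is monotone and commutes with the addition of constants. Set
$$H_p=FU_ph,\qquad H_q=FU_qh,\qquad H_{pq}=FU_qU_ph,\qquad H_{qp}=FU_pU_qh.$$
Then $H=H_{pq}$, $H^{(i+1)}=H_p$ and $H^{(i)}=H_q$. Exchanging $p$ and $q$ preserves the joint law of $(h,p,q,F)$, so
$$a_i-a_{i+1}=\tfrac12\,\mathbb E\Big[\big(\psi([H_{pq}])-\psi([H_{qp}])\big)\big(H_p(x)-H_q(x)\big)\Big].\tag{6}$$

We claim that the integrand is nonnegative. By symmetry, we may suppose that $H_p(x)>H_q(x)$.

By Lemma 2.1 (i) and (ii), both $U_qU_ph$ and $U_pU_qh$ lie between $U_ph$ and $U_qh+1$. So $H_{pq}(x)$ and $H_{qp}(x)$ both lie between $H_p(x)$ and $H_q(x)+1\le H_p(x)$. They are therefore equal.

Next, $H_p(x)>H_q(x)$ forces $U_ph\not\le U_qh$. Lemma 2.1 (iv) then gives $H_{pq}\ge H_{qp}$. As the two functions agree at $x$, we get $[H_{pq}]\ge[H_{qp}]$, which proves the claim.

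Thus $a_n\le a_1$, and we let $n\to\infty$. $\square$

The passage from such a comparison to convex order is analogous to the size-bias arguments of [7].

**Proposition 3.1.** *In the stationary finite system, $\mathcal J_t(x)\le_{cx}P_{Jt}$ for all $x\in[0,N]$ and $t\ge0$.*

*Proof.* It suffices to consider convex $\phi$ of at most exponential growth. Write $\nabla\phi(k)=\phi(k+1)-\phi(k)$.

The difference $\phi(\mathcal J_t(x))-\phi(0)$ is a sum over the times $s\le t$ at which $h(x)$ increases. The term for $s$ is $\nabla\phi(\mathcal J_t(x)-\mathcal J_s(x))$. By stationarity and the Markov property,
$$\frac{d}{dt}\mathbb E_\pi\phi(\mathcal J_t(x))=J\,\mathbb E_{\hat\pi}\nabla\phi(\mathcal J_t(x)).$$
Since $\nabla\phi$ is nondecreasing, so is $[h]\mapsto\mathbb E_h\nabla\phi(\mathcal J_t(x))$. Lemma 3.1 gives
$$\frac{d}{dt}\mathbb E_\pi\phi(\mathcal J_t(x))\le J\,\mathbb E_\pi\nabla\phi(\mathcal J_t(x)).\tag{7}$$

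Now let $\phi_s(k)=\mathbb E\phi(k+P_{J(t-s)})$. This function is convex and satisfies $\partial_s\phi_s=-J\nabla\phi_s$. By (7), $s\mapsto\mathbb E_\pi\phi_s(\mathcal J_s(x))$ is nonincreasing. Compare its values at $s=0$ and $s=t$. $\square$

## 4. Proof of Theorem 2.1

### 4.1 Stationary measures with a prescribed current

**Proposition 4.1.** *Let $\lambda<\rho$ belong to $\mathcal R$, and let $J$ lie strictly between $G(\lambda)$ and $G(\rho)$. There is $\mu\in\mathcal E_Q$ under which the density lies almost surely in $[\lambda,\rho]$, and such that*
$$\int g(\alpha)\,\mathbb E_{\alpha,\eta}\big[\phi(\mathcal J_t(0))\big]\,d\mu\le Q(g)\,\mathbb E\phi(P_{Jt})\tag{8}$$
*for all $t\ge0$, continuous $g\ge0$, and convex Lipschitz $\phi$.*

*Proof.* We first assume $G(\lambda)<J<G(\rho)$. The changes for the other case are given at the end of each step.

*Step one: a finite system with current $J$.* Choose $\delta>0$ such that $\lambda<\rho-2\delta$ and $G(\rho)-V\delta>J$. Set
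$$r=\rho-\delta,\qquad r_\pm=r\pm\delta/2,\qquad n_\pm=\lfloor r_\pm N\rfloor.$$
We show that, for $\beta=1$, the finite system has mean current larger than $J$ when $\alpha$ belongs to a set $\mathbf A_N$ with $Q(\mathbf A_N)\to1$.

Delete each particle of the initial configuration of $h^\rho$ independently with probability $\delta/\rho$. Let $\bar h$ be the resulting height process on $\mathbb Z$, with $\bar h_0(0)=0$ and the same marks as $h^\rho$. Then
$$\bar h_0(x)-h_0^\rho(x)=\delta x+o(N)$$
uniformly for $|x|\le2N$. Put $t_N=N/(8V)$, and use (3) with $R=N/8$ together with (4). With probability tending to one, for all $x\in[0,N]$ and $t\le t_N$,
$$|\bar h_0(x)+rx|=o(N),\qquad \big|\bar h_t(x)+rx-G(\rho)t\big|\le\delta N/8+o(N).\tag{9}$$
Here $o(N)$ can be taken deterministic. On this event, $n_-<n(\bar h_t)<n_+$ for all $t\le t_N$.

For the finite system with $\beta=1$, let
$$m(h)=\min_{0\le x\le N}\big(h(x)+rx\big).$$
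Apply (5) to $\bar h$ plus a suitable integer. On the event (9), whatever the initial state $h_0$,
$$m(h_{t_N})\ge m(h_0)+(G(\rho)-V\delta)\,t_N-o(N).$$
The conditional probability of (9) given $\alpha$ tends to one in $Q$-probability. Moreover $m(h_t)$ never decreases and stays within $KN$ of $h_t(0)$. Repeating the comparison on successive time intervals of length $t_N$, with a fresh copy of $\bar h$ each time, proves the claim.

For $\alpha\in\mathbf A_N$, continuity in $\beta$ gives a smallest $\beta$ for which the mean current is exactly $J$. We use this value from now on, and take $\beta=1$ for $\alpha\notin\mathbf A_N$.

If $G(\rho)<J<G(\lambda)$, choose $\delta$ with $\lambda+2\delta<\rho$ and $G(\lambda)-V\delta>J$, and take $r=\lambda+\delta$. Build $\bar h$ from $h^\lambda$ by filling each vacancy with probability $\delta/(K-\lambda)$. In both cases, $\lambda<r_-<r_+<\rho$.

*Step two: local densities lie between $\lambda$ and $\rho$.* Sample $\alpha$ from $Q$. Given $\alpha$, run the stationary finite system $h$ and the processes $h^\lambda,h^\rho$ with the same marks. We may ignore the event $\alpha\notin\mathbf A_N$.

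Let $d$ be either $h-h^\lambda$ or $h^\rho-h$. It is $K$-Lipschitz in space. Its mean growth rate $\kappa$ is $J-G(\lambda)$ or $G(\rho)-J$, and is positive. Choose $A$ with $A\kappa>K$ in both cases, and $\varepsilon>0$ with
$$4K\varepsilon<\min(r_--\lambda,\ \rho-r_+).$$
Put $T=AN$ and $I_N=\mathbb Z\cap[\varepsilon N,2\varepsilon N]$. The following three statements hold uniformly in $x\in I_N$.

(a) With probability tending to one, $d_t(y)\le d_t(x)$ for all $t\le T$ and $y\in(N-M,N]$. Indeed, (4) and the constraint on $n(h)$ give $d_t(0)-d_t(N)\ge4K\varepsilon N$ for all $t\le T$, whereas $d_t(0)-d_t(x)\le2K\varepsilon N$.

(b) With probability tending to one, $d_T(x)\ge d_0(x)+KN$. This follows from (4), Proposition 3.1 and the choice of $A$.

(c) The variables $W=\sup_{t\le T}d_t(x)-d_T(x)$ are tight. To see this, write $d=h'-h''$, and choose $j$ strictly between the mean currents of $h''$ and $h'$. Then
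$$W\le\sup_{s\le T}\big\{js-h'_T(x)+h'_{T-s}(x)\big\}+\sup_{s\le T}\big\{h''_T(x)-h''_{T-s}(x)-js\big\}.$$
For $h^\lambda$ or $h^\rho$, extend the stationary process to negative times. The ergodic theorem bounds the corresponding supremum in law by a finite variable independent of $x$ and $T$. For $h$, apply Proposition 3.1 with $\phi(k)=e^{\pm\theta k}$ and $\theta$ small, and sum over integer values of $s$. This gives an exponential tail, uniform in $N$, $x$ and $\alpha\in\mathbf A_N$.

Let $D=\sup_{t\le T}d_t(x)+KM$, and work on the events in (a) and (b). Then $d_0\le D$ on $[x-M,N]$. Also $d_t\le D$ on $[x-M,x]\cup(N-M,N]$ for all $t\le T$.

A mark that changes a height in $(x,N-M]$ acts by the same rule in the finite and infinite systems, and it only involves heights in $[x-M,N]$. Lemma 2.1 (ii), applied to the successive marks, gives $d_t\le D$ on all of $[x-M,N]$. Hence, for fixed $\ell$,
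$$d_T(x+\ell)-d_T(x)\le W+KM.$$
For the two choices of $d$, this reads
$$\sum_{z=x+1}^{x+\ell}\eta_T^\lambda(z)-W'\ \le\ \sum_{z=x+1}^{x+\ell}\eta_T(z)\ \le\ \sum_{z=x+1}^{x+\ell}\eta_T^\rho(z)+W'',\tag{10}$$
where $W'$ and $W''$ are tight and do not depend on $\ell$.

If $G(\rho)<J<G(\lambda)$, both choices of $d$ have a negative growth rate. Take $A|\kappa|>K$, $I_N=\mathbb Z\cap[N-2\varepsilon N,N-\varepsilon N]$ and $W=d_T(x)-\inf_{t\le T}d_t(x)$. Statement (a) becomes $d_t(y)\ge d_t(x)$ for $y\in[0,M]$, and (b) becomes $d_T(x)\le d_0(x)-KN$. The comparison on $[0,x+M]$ gives
$$d_T(x-\ell)\ge d_T(x)-W-KM,$$
which is (10) for the sites of $(x-\ell,x]$.

*Step three: infinite volume.* Let $\mu_N$ be the law of $\tau_x(\alpha,\eta)$. Here $\alpha$ has law $Q$, $\eta$ has the stationary law of the finite system and is extended by zero, and $x$ is uniform on $I_N$. Let $\mu$ be a subsequential weak limit. It is shift invariant and has first marginal $Q$.

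The distance from $I_N$ to the boundary tends to infinity. So, by finite propagation, the finite and infinite dynamics started from $\eta$ agree near $x$ up to any fixed time, with probability tending to one. The infinite dynamics is Feller on $\mathbf A\times\mathbf X$. Stationarity therefore passes to the limit, and $\mu\in\mathcal E_Q$.

In the same way, Proposition 3.1 gives (8). The required uniform integrability holds because the current is dominated by $P_{Mt}$. Finally, letting $N\to\infty$ and then $\ell\to\infty$ in (10) shows that the density lies in $[\lambda,\rho]$, $\mu$-almost surely. $\square$

### 4.2 Conclusion

*Proof of (i).* Let $(\lambda,\rho)$ be a connected component of $[0,K]\setminus\mathcal R$, and suppose that $G(\lambda)\ne G(\rho)$. Choose $J$ strictly between these values, and take $\mu$ from Proposition 4.1. Decomposing $\mu$ into equilibria gives
$$\mu=\theta\nu^\lambda+(1-\theta)\nu^\rho\qquad\text{for some }\theta\in[0,1].$$
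Under $\mu$, the ratio $\mathcal J_t(0)/t$ therefore converges to $G(\lambda)$ or to $G(\rho)$. On the other hand, (8) with $g=1$ gives
$$\mathbb E_\mu|\mathcal J_t(0)-Jt|\le\sqrt{Jt},$$
so this ratio converges to $J$ in $L^1$. This is a contradiction. Hence $G$ is constant on each gap, and $[0,K]\setminus\mathcal R\subset\mathcal P$.

*Proof of (ii).* Let $\rho\notin\mathcal P$. Every interval around $\rho$ contains two points with different values of $G$. If one of them lies in a gap, replace it by the endpoint of that gap on the side of $\rho$. By (i), this does not change its flux.

We thus obtain $\lambda_k<\rho_k$ in $\mathcal R$, both tending to $\rho$, with $G(\lambda_k)\ne G(\rho_k)$. Proposition 4.1 provides measures $\mu_k$ with currents $J_k\to G(\rho)$. They are mixtures of the $\nu^s$ with $s\in[\lambda_k,\rho_k]$, so they converge to $\nu^\rho$.

Consequently $\nu^\rho$ satisfies (8) with $J=G(\rho)$. As $g$ is arbitrary, the inequality holds conditionally on $\alpha$, for $Q$-a.e. $\alpha$. It suffices to use rational $t$ and the countably many functions $\phi(n)=\pm n$ and $\phi(n)=(n-l)^+$ with $l\in\mathbb Z$. Shift invariance gives (2) at every bond. $\square$

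## 5. The $K$-exclusion process

For the rates (1), a mark $(x,u)$ with $u<\alpha(x)$ replaces $h(x)$ by
$$\min\{h(x)+1,\ h(x-1),\ h(x+1)+K\}.$$
The minimum of two height processes driven by the same marks is therefore a height process, as in [14].

**Lemma 5.1.** *If $\rho_1<\rho_2<\rho_3$ belong to $\mathcal R$, then*
$$\kappa:=\frac{G(\rho_2)-G(\rho_1)}{\rho_2-\rho_1}-\frac{G(\rho_3)-G(\rho_2)}{\rho_3-\rho_2}>0.$$

*Proof.* Couple the three equilibria so that $\eta^1\le\eta^2\le\eta^3$, with heights vanishing at $(t,x)=(0,0)$. The functions $A=h^2-h^1$ and $B=h^3-h^2$ are nonincreasing in space. Define
$$E_t=\big\{(k,l)\in\mathbb Z^2:\ h_t^2\ge\min(h_t^1+k,\ h_t^3-l)\text{ on }\mathbb Z\big\}.$$
Thus $(k,l)\in E_t$ if and only if every $z$ satisfies $A_t(z)\ge k$ or $B_t(z)\le l$. By the preceding remark and Lemma 2.1 (ii), $E_t$ increases with $t$.

*Step one: $E_t$ gains many points.* Fix a large integer $m$. Call $(s,x)\in\mathbb Z^+\times\mathbb Z$ *good* if the following hold:

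- at time $s$, $\eta^2(x)>\eta^1(x)$, and $\eta^3>\eta^2$ at some site of $(x,x+m]$;
- during $(s,s+1]$ there is no mark at $x-1$ or $x+m$, and the marks in between consist of $Km(m+1)$ sweeps by unit marks.

We have $\mathbb P(\eta^2(x)>\eta^1(x))\ge(\rho_2-\rho_1)/K$. The probability that $\eta^3=\eta^2$ on $(x,x+m]$ tends to zero as $m\to\infty$, uniformly in $(s,x)$, because the marginals have different densities. So every point is good with probability at least some $p_0>0$.

To a good point attach
$$(k,l)=(A_s(x)+1,\ B_s(x)-1).$$
This pair does not belong to $E_s$, and we claim that it belongs to $E_{s+1}$. At time $s+1$ we still have $A(x-1)\ge k$ and $B(x+m)\le l$, which settles the sites $z\le x-1$ and $z\ge x+m$. In between, the sweeps have packed each configuration, so
$$h^i(z)=\min\{h^i(x-1),\ h^i(x+m)+K(x+m-z)\}.$$
This gives $h^2(z)\ge\min(h^1(z)+k,\,h^3(z)-l)$, as claimed.

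Different good points have different pairs. For different times this follows from the monotonicity of $E_t$. For the same time, the values $A_s(x)$ differ.

*Step two: these points cannot fit if $\kappa\le0$.* Suppose $\kappa\le0$, and consider the good points in $[0,n)\times[1,n]$. Put
$$\Delta(k,l)=\frac{k}{\rho_2-\rho_1}-\frac{l}{\rho_3-\rho_2}.$$
By (4), with probability tending to one, all their pairs satisfy $|k|+|l|=O(n)$ and
$$\Delta(k,l)=\kappa s+o(n)\le o(n).$$
Such a pair is not in $E_0$. So some $z$ satisfies $A_0(z)<k$ and $B_0(z)>l$. The law of large numbers at time zero forces $z=O(n)$, and then
$$\Delta(k,l)>\Delta(A_0(z),B_0(z))=o(n).$$
Only $o(n^2)$ integer pairs satisfy these conditions. The number of good points is at most $n^2$, so its mean is $o(n^2)$. This contradicts the lower bound $p_0n^2$. $\square$

*Proof of Theorem 2.2.* By Lemma 5.1, $G$ is the linear interpolation of a strictly concave function on $\mathcal R$. It is therefore concave, and strictly monotone on each side of $[\rho_-,\rho_+]$. Theorem 2.1 and the closedness of $\mathcal R$ give $[0,\rho_-]\cup[\rho_+,K]\subset\mathcal R$. Lemma 5.1 then gives strict concavity on these intervals, and excludes any point of $\mathcal R$ between $\rho_-$ and $\rho_+$. $\square$

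## Appendix. Proof of Proposition 2.1

*Density and current.* Let $\nu$ be an equilibrium. Let $Y$ be either the density of $\eta_0$ or $\lim_t\mathcal J_t(0)/t$. These limits exist by Birkhoff's theorem, are bounded, and are invariant under space and time shifts.

Put $y(\alpha,\eta_0)=\mathbb E[Y|\alpha,\eta_0]$. The Markov property and martingale convergence give $y(\alpha,\eta_t)\to Y$. By stationarity, $y(\alpha,\eta_t)=Y$ almost surely for each $t$.

Suppose $y$ is not constant. Conditioning $\nu$ on $\{y>a\}$ and on its complement, for a suitable $a$, gives two different stationary and shift invariant measures. Their first marginals are shift invariant and absolutely continuous with respect to $Q$, so they equal $Q$. This contradicts extremality. Hence $Y$ is constant.

*Ordering.* Couple two equilibria, with densities $\lambda\le\rho$, using the same environment and marks. A Cesàro limit gives a stationary and shift invariant coupling $(\alpha,\eta,\xi)$.

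By Lemma 2.1 (iii) and conservation of particles, no mark increases $\sum|\eta-\xi|$ over the sites it involves. Since $\mathbb E|\eta(0)-\xi(0)|$ is constant in time, discrepancies disappear at rate zero.

If $\eta-\xi$ takes both signs in a finite interval, unit marks can pack both configurations at its right end. They are then ordered in that interval, so discrepancies have disappeared. Hence $\eta$ and $\xi$ are almost surely ordered. Comparing densities gives
$$\eta\le\xi,\qquad\mathbb E|\eta(0)-\xi(0)|=\rho-\lambda.\tag{11}$$
In particular, an equilibrium is determined by its density.

*Continuity.* By (11), $|\nu^\rho(f)-\nu^\lambda(f)|\le C_f|\rho-\lambda|$ for every bounded $f$ that is local in $\eta$. This proves weak continuity, and the Lipschitz property of $G$.

If $\rho_n\in\mathcal R$ and $\rho_n\to\rho$, then $\nu^{\rho_n}$ converges to some $\nu\in\mathcal E_Q$. By (11),
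$$\nu\Big|\ell^{-1}\sum_{z=1}^\ell\eta(z)-\rho\Big|\le\nu^{\rho_n}\Big|\ell^{-1}\sum_{z=1}^\ell\eta(z)-\rho_n\Big|+2|\rho_n-\rho|.$$
So $\nu$ has almost sure density $\rho$, as do its extremal components. Thus $\rho\in\mathcal R$. The empty and full configurations give $0,K\in\mathcal R$. $\square$

## References

[1] C. Bahadoran, T. Bodineau. Quantitative estimates for the flux of TASEP with dilute site disorder. arXiv:1602.06718.

[2] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. *Ann. Probab.* 34 (2006).

[3] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Strong hydrodynamic limit for attractive particle systems on $\mathbb Z$. arXiv:0804.2345.

[4] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Euler hydrodynamics for attractive particle systems in random environment. arXiv:1201.2160.

[5] P. J. Burke. The output of a queuing system. *Oper. Res.* 4 (1956).

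[6] C. Cocozza-Thivent. Processus des misanthropes. *Z. Wahrsch. Verw. Gebiete* 70 (1985).

[7] F. Daly, C. Lefèvre, S. Utev. Stein's method and stochastic orderings. *Adv. Appl. Probab.* 44 (2012).

[8] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

[9] J. Krug. Phase separation in disordered exclusion models. arXiv:cond-mat/9912411.

[10] T. M. Liggett. Coupling the simple exclusion process. *Ann. Probab.* 4 (1976).

[11] J. Mairesse, B. Prabhakar. The existence of fixed points for the $\cdot/GI/1$ queue. *Ann. Probab.* 31 (2003).

[12] OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math (2026).

[13] F. Rezakhanlou. Continuum limit for some growth models II. *Ann. Probab.* 29 (2001).

[14] T. Seppäläinen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. *Ann. Probab.* 27 (1999).

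[15] A. Sly. Note on the flux for TASEP with general disorder. arXiv:1609.06589.

[16] G. Tripathy, M. Barma. Driven lattice gases with quenched disorder: exact results and different macroscopic regimes. arXiv:cond-mat/9711302.
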